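\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.4cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\alph*),leftmargin=*}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{setting}[theo]{Setting}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Db}{\overline{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\dist}{\operatorname{dist}}
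\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Effective equimultiplicity]{Holomorphic discs in Milnor fibrations\\ and effective equimultiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fern\'andez de Bobadilla and Pe{\l}ka proved that $\mu$-constant families of isolated hypersurface singularities are equimultiple. We strengthen their theorem to a sharp inequality for a single function. If the origin is the only critical point of $f$ in the unit ball of $\C^n$, then the norm of the initial form of $f$ is at least $\int_0^1\min_{|z|=r}|df|\,dr$. We also extend the theorem to deformations which are not $\mu$-constant. The failure of equimultiplicity is bounded, with explicit exponents, by the spread of the critical values, and also by the jump of the Milnor number. The proofs apply Leray--Schauder degree to the Witten equation on an annulus.
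\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be a holomorphic function on the open unit ball $\B\subseteq\C^n$, with $f(0)=0$ and with an isolated critical point at the origin. We write $\mu(f)$ for its Milnor number and $\nu(f)\geq 2$ for its multiplicity. The \emph{initial form} $\ini(f)$ is the homogeneous part of $f$ of degree $\nu(f)$, and $\|\ini(f)\|$ is the supremum of its modulus on $\B$.

The \emph{$f$-length} of a path $c$ is $\int |df(c)|\,|\dot c|$, and $\dist_f(x,y)$ is the infimum of the $f$-lengths of paths from $x$ to $y$. Let $\delta(f)>0$ be the supremum of the numbers $\delta$ such that the set $\{z\in \B:\dist_f(0,z)\leq\delta\}$ is compact and contains no critical point other than $0$. Thus $\delta(f)$ is the $f$-distance from the origin to the other critical points and to the boundary. Our main theorem produces a holomorphic $\nu(f)$-fold section of $f$ over the whole disc of radius $\delta(f)$. Below, $\D\subseteq \C$ is the open unit disc.

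\begin{theo}\label{theo:main}
There is a holomorphic map $\gamma\colon\D\to\B$ such that $\gamma(0)=0$ and
\[
f(\gamma(s))=\delta(f)\, s^{\nu(f)}.
\]
Consequently $\|\ini(f)\|\geq\delta(f)$. In particular, if $0$ is the only critical point of $f$ in $\B$, then
\begin{equation}\label{eq:main}
\|\ini(f)\|\ \geq\ \int_0^1\min_{|z|=r}|df(z)|\,dr .
\end{equation}
\end{theo}

For every dimension and every multiplicity, the constant $1$ in both inequalities is optimal, see Example \ref{ex:sharp}. The right-hand side of \eqref{eq:main} is continuous in $f$, so the initial form cannot tend to zero unless the critical point splits. This recovers the theorem of Fern\'andez de Bobadilla and Pe{\l}ka.

\begin{cor}[{\cite[Theorem 1.1]{FP}}]\label{cor:FP}
A continuous family of power series with constant finite Milnor number has constant multiplicity.
\end{cor}

The next two theorems drop the assumption that $\mu$ is constant. For a function $g$ on $\B$ with finite critical set $\Crit g$, put
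\[
\eps(g)=\max\{|g(p)-g(q)| : p,q\in\Crit g\}.
\]

\begin{theo}\label{theo:stable}
Assume that $f$ is holomorphic near $\overline{\B}$ and that $0$ is its only critical point in $\overline{\B}$. Put $\mu=\mu(f)$ and $\nu=\nu(f)$. There is $C>0$ such that for every holomorphic $g\colon \B\to\C$ with $\sup_\B|dg-df|$ small enough, and all $p,q\in\Crit g$, we have
\begin{equation}\label{eq:stable}
|p-q|\leq C\,\eps(g)^{\frac{1}{\mu+1}}
\qquad\text{and}\qquad
|D^kg(p)|\leq C\,\eps(g)^{\frac{\nu-k}{\mu+1}}\quad\text{for } 2\leq k<\nu .
\end{equation}
If moreover, for some $c>0$ and $L\geq 1$, the function $g$ satisfies
\begin{equation}\label{eq:Loj}
|dg(z)|\geq c\min_{p\in\Crit g}|z-p|^{L}\qquad\text{for all } z\in\B,
\end{equation}
then \eqref{eq:stable} holds with $L$ in place of $\mu$, and with $C$ depending only on $f$, $c$ and $L$.
\end{theo}

Members of a $\mu$-constant family have $\eps(g)=0$, so Theorem \ref{theo:stable} contains Corollary \ref{cor:FP}. Its exponents are attained, see Example \ref{ex:Fermat}; we do not claim that they are optimal for each individual $f$.

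\begin{theo}\label{theo:jump}
Let $f_t=F_0+tF_1+t^2F_2+\cdots$ be a holomorphic deformation of an isolated singularity $f_0=F_0$, with $f_t(0)=0$. Let $d=\mu(f_0)-\mu(f_t)$, for small $t\neq0$, be the jump of the Milnor number at the origin. Then
\[
\nu(F_k)\geq\nu(f_0)-kd\qquad\text{for all } k\geq 0.
\]
In particular, every linear deformation $f_t=f_0+tF_1$ satisfies, for small $t\neq 0$,
\begin{equation}\label{eq:jump}
\nu(f_0)-\nu(f_t)\leq\mu(f_0)-\mu(f_t).
\end{equation}
\end{theo}

The case $d=0$ is again the equimultiplicity theorem. We were unable to decide whether \eqref{eq:jump} holds for all nonlinear deformations, see Question \ref{q:jump}.

\subsection{Summary of the method}

Put $\nu=\nu(f)$. We look for maps $z$ from the Riemann sphere to $\B$ which vanish at $0$, solve the equation
\[
2\bar s\,\frac{\partial z}{\partial\bar s}=-\lambda\Big(\frac{s}{|s|}\Big)^{\nu}\ \overline{df(z)}
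\]
on an annulus surrounding $\D$, and are holomorphic elsewhere. The parameter $\lambda$ is large. The argument has three steps.

\smallskip\noindent\textbf{1.} An energy estimate shows that a solution which is fairly small on the annulus is in fact very small there, unless the coefficient of $s^\nu$ in $f(z(s))$ is about $\delta(f)$ or larger. For such very small solutions, $s^{-\nu}f(z(s))$ is almost a real constant on $\D$.

\smallskip\noindent\textbf{2.} The equation is invariant under the rotation of order $\nu$, which acts freely on the nonzero solutions. Hence the algebraic count of solutions is not zero.

\smallskip\noindent\textbf{3.} Using a direction in which $\ini(f)$ does not vanish, we deform the problem to one with no small solutions. So some solution escapes during the deformation. By Step 1, it can escape only by the growth of that coefficient, and this gives the disc $\gamma$.

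\smallskip
The tools are borrowed. The equation is Witten's \cite{Wi}, see also \cite{FJR,GMW}. The function $\dist_f$ is the Agmon distance \cite{Ag}, and bounding its variation by the energy is the Modica--Mortola argument \cite{Mo}. Holomorphic sections with boundary on vanishing cycles were used by Seidel \cite{Se}. The idea that the multiplicity is detected by a Cauchy--Riemann problem for the $\nu$-th iterate of the monodromy comes from McLean \cite{McL} and \cite{FP}. We use no results of these two papers, and neither Floer homology nor resolution of singularities.

\subsection{Outline}

Section \ref{sec:prelim} collects standard tools. Section \ref{sec:Witten} sets up the equation and proves the estimates of Step 1, in a generality which covers both Theorem \ref{theo:main} and Theorem \ref{theo:stable}. These are proved in Sections \ref{sec:main} and \ref{sec:stable}. Theorem \ref{theo:jump} is deduced in Section \ref{sec:jump}.

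\subsection{A brief history}

Zariski \cite{Za} asked whether the multiplicity of a hypersurface germ is determined by its embedded topology. Recent preprints \cite{OA} give counterexamples, so one cannot expect a purely topological reason for Corollary \ref{cor:FP}. Before \cite{FP}, that corollary was known in special cases, for instance for deformations of quasihomogeneous germs \cite{Gr,OS}.

For $n=1$, Theorem \ref{theo:main} is the Schwarz lemma for the inverse of $f^{1/\nu}$. We know of no earlier version for $n\geq2$. For $\eps(g)=0$, the first inequality in \eqref{eq:stable} is the non-splitting theorem of Gabrielov, Lazzeri and L\^e \cite{Ga,La,Le}, and the second one then is \cite{FP}. In a finite-dimensional family, these results and the {\L}ojasiewicz inequality give \eqref{eq:stable} with unspecified exponents.

For $d=0$, Pl\'enat and Trotman \cite{PT} proved that $\nu(F_k)\geq\nu(f_0)-k+1$. The last step in our proof of Theorem \ref{theo:jump} follows their method of testing an inequality on monomial arcs. For linear deformations of homogeneous plane curve germs, Krasi\'nski and Zakrzewska \cite{KZ} determined the least jump of $\mu$ for a given multiplicity of $F_1$.

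\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $B_r\subseteq\C^n$ for the open ball of radius $r$ centered at $0$, and $[s^j]u$ for the $j$-th Taylor coefficient of a function $u$ at $s=0$. On $\PP^1\setminus\{0,\infty\}$ we use coordinates $s=e^{\tau+i\theta}$, and we put
\[
\Db=\partial_\tau+i\partial_\theta=2\bar s\,\frac{\partial}{\partial\bar s},\qquad A=\{0\leq\tau\leq1\}.
\]
The symbol $\oint_c$ is the mean value over the circle $\{\tau=c\}$. Area integrals are taken with respect to $d\tau\,d\theta/2\pi$, so $A$ has area $1$. Let $E$ be the real Banach space of continuous maps $\PP^1\to\C^n$ with the supremum norm. For $z\in E$ put
\[
\omega(z)=\int_A|z| .
\]

\subsection{The Cauchy transform}\label{sec:Cauchy}

We use two classical facts, see \cite{Ve}. First, let $Y\colon A\to\C^n$ be bounded and measurable, and extend it by zero. There is a unique $TY\in E$ with $\Db(TY)=Y$ and $TY(0)=0$. It lies in $W^{1,p}$ for all $p<\infty$, and the operator $T\colon L^\infty(A)\to E$ is compact.

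The second fact is the similarity principle. A function $u\in W^{1,p}_{\mathrm{loc}}$, $p>2$, with $|\partial u/\partial\bar s|\leq C|u|$ is locally the product of a holomorphic function and a nowhere vanishing continuous one. So on a connected domain, either $u\equiv0$, or every zero of $u$ is isolated and has positive winding number.

\subsection{Degree modulo $p$}

We write $\deg(K,\cO)$ for the Leray--Schauder degree of $\id-K$ on a bounded open set $\cO$. The next congruence is a classical form of the Borsuk theorem, cf.\ \cite{KrZ}.

\begin{lema}\label{lem:modp}
Let $p$ be a prime, and let $G=\Z/p$ act on $E$ by linear isometries. Let $K\colon E\to E$ be continuous and equivariant, with relatively compact image. Let $\cO$ be a bounded invariant open set such that $K$ has no fixed point on $\partial\cO$. Then $\deg(K,\cO)\equiv\deg(K|_{E^G},\cO\cap E^G)\pmod p$.
\end{lema}

\begin{proof}
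Approximating $K$ by a map with finite-dimensional image and averaging over $G$, we reduce to the case $\dim E<\infty$. Choose an invariant splitting $E=E^G\oplus E'$. Replace $K(x,y)$ by $K(x,\chi(y)y)$, where $\chi\colon E'\to[0,1]$ is invariant, vanishes near $0$, and equals $1$ outside a small ball. This changes neither degree. Near $E^G$ the new map takes values in $E^G$, so the fixed points lying in $E^G$ contribute $\deg(K|_{E^G},\cO\cap E^G)$. The other fixed points form a compact subset of the open set where $G$ acts freely. A small equivariant perturbation makes them nondegenerate. They then fall into orbits of $p$ points of equal index.
\end{proof}

\section{The Witten equation on an annulus}\label{sec:Witten}

In this section we write the equation as a fixed point problem and estimate its solutions. The estimates are stated in Proposition \ref{prop:key} and proved in Sections \ref{sec:apriori}--\ref{sec:gap}.

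\begin{setting}\label{setting}
Fix an integer $j\geq1$ and real numbers $0<R_0<R<1$, $0<\delta<\delta'$ and $a>0$. Let $g$ be a holomorphic function on a domain containing $B_R$, with $g(0)=0$ and $|dg|\leq a$ on $B_R$. Put $\phi=\dist_g(0,\cdot)$, and assume that $\{\phi\leq\delta'\}$ is a compact subset of $B_{R_0}$.

Throughout this section, $C$ denotes positive constants depending only on $n,j,R_0,R,\delta,\delta',a$. We assume nothing about the critical points of $g$.
\end{setting}

\subsection{The fixed point problem}

To keep solutions inside $B_R$, we change the metric near its boundary. Fix a smooth convex function $\chi$ which vanishes on $(-\infty,-\log(R^2-R_0^2)]$ and has slope $1$ near $+\infty$. Let $h$ be the K\"ahler metric on $B_R$ with potential
\[
|z|^2+\chi\big(-\log(R^2-|z|^2)\big).
\]
It is Euclidean on $B_{R_0}$, and $|V|^2\leq C(R-|z|)\,|V|_h^2$ for every tangent vector $V$ at $z$. Let $X$ be the gradient of $\Re g$, that is, $h(V,X)=dg(V)$ for all $V$. Then
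\begin{equation}\label{eq:X}
dg(X)=|X|_h^2,\qquad |X(z)|\leq C\,(R-|z|),\qquad |X|_h=|dg|\ \text{ on } B_{R_0}.
\end{equation}
We extend $X$ by zero to a continuous vector field on $\C^n$.

Let $\Phi\colon B_R\to[0,\infty)$ be the minimum of the constant $a+\delta'$ and of the distance from $0$ for the length element $|X|_h|dz|_h$. This element dominates $|dg(dz)|$, and on $B_{R_0}$ it is the element of $g$-length. Hence
\begin{equation}\label{eq:Phi}
|g|\leq\Phi\leq C|z|,\qquad \{\Phi\leq\delta'\}=\{\phi\leq\delta'\},\qquad \Phi=\phi\ \text{ on } \{\phi\leq\delta'\}.
\end{equation}

\begin{definition}\label{def:seed}
A \emph{seed} for $g$ is a pair $(S,\sigma)$, where $S\colon\C\to\C^n$ is a polynomial map of degree at most $j$ with $S(0)=0$, the number $\rho=\max_{|s|\leq1}|S|$ satisfies $0<\sigma\leq\rho<R_0/2$, and
\[
\Re\,[s^j]\,g(S(s))\geq\sigma\sup_{B_{2\rho}}|dg| .
\]
\end{definition}

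Fix a seed. Let $b\colon\PP^1\to\overline\D$ be the Lipschitz function $b=e^{-|\tau-2|+i\theta}$, so that $b=e^{-2}s$ for $\tau\leq2$. Choose a continuous function $\kappa\colon E\to[0,1]$ with $\kappa(\psi)=1$ if $\sup_{\tau\geq2}|\psi|\leq\sigma/2$, and $\kappa(\psi)=0$ if $\sup_{\tau\geq2}|\psi|\geq\sigma$. For $\lambda\geq0$ and $\alpha\in[0,1]$ define $K_{\lambda,\alpha}\colon E\to E$ by
\begin{equation}\label{eq:K}
K_{\lambda,\alpha}(z)=\psi+S(\beta b),\qquad\text{where}\quad \psi=T\big(-\lambda e^{ij\theta}X(z)\big),\quad \beta=\alpha\,\kappa(\psi).
\end{equation}
For bounded $\lambda$ this is a continuous family of maps with values in a compact subset of $E$. The map $K_{\lambda,0}$ needs no seed. It commutes with the rotations of $\PP^1$ by $j$-th roots of unity, and $K_{0,0}=0$.

A fixed point $z$ of $K_{\lambda,\alpha}$ lies in $W^{1,p}$ for all $p<\infty$, vanishes at $0$, is holomorphic on $\D$ and on $\{1<\tau<2\}$, and satisfies
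\begin{equation}\label{eq:Witten}
\Db z=-\lambda e^{ij\theta}X(z)\quad\text{on } A.
\end{equation}
We will see in Lemma \ref{lem:max} that $|z|<R$. So for $\lambda>0$ we can define
\[
v=\Phi\circ z,\qquad A'=A\cap\{v\leq\delta'\},\qquad \eta=\int_Av+\frac1\lambda .
\]
On the unit circle we put
\[
U=s^{-j}g(z)=\sum_{k>-j}U_ks^k,\qquad P=\Re U_0+2\Re\sum_{k<0}U_ks^k .
\]
Note that $U_k=[s^{j+k}]\,g(z(s))$.

\begin{prop}\label{prop:key}
There is $\omega_0>0$, depending on the same data as $C$, such that every fixed point $z$ of $K_{\lambda,\alpha}$ with $\lambda>0$ has the following properties.
\begin{enumerate}
\item\label{item:zero} We have $|z|<R$. If $\alpha=0$ and $U_0=0$, then $z=0$.
\item\label{item:seed} If $\alpha=1$, then $\oint_1|z|\geq\sigma/C$.
\item\label{item:energy} We have $\int_{A'}|dg(z)|^2\leq C/\lambda$ and $\oint_0|U-P|^2+\oint_1v\leq C\eta$.
\item\label{item:gap} If $P\leq\delta$ on the unit circle, $\omega(z)\leq\omega_0$ and $\lambda\geq1/\omega_0$, then
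\[
\omega(z)\leq2\int_{A'}|z|+\frac1\lambda\qquad\text{and}\qquad\eta\leq2\int_{A'}v+\frac2\lambda .
\]
\end{enumerate}
\end{prop}

For the rest of this section we fix such a $z$, with $\psi$ and $\beta$ as in \eqref{eq:K}. If $\beta>0$, then on $\{\tau\geq2\}$ we have $|\psi|<\sigma$, and hence $|z|<2\rho<R_0$.

\subsection{A priori bounds}\label{sec:apriori}

\begin{lema}\label{lem:max}
We have $|z|<R$ on $\PP^1$.
\end{lema}

\begin{proof}
Suppose that $|z|$ attains its maximum $R'\geq R$ at $s_0$. Put $\Omega=\PP^1$ if $\beta=0$, and $\Omega=\{|s|<e^2\}$ if $\beta>0$. Then $s_0\in\Omega$. Choose a linear form $\ell$ of norm $1$ with $\ell(z(s_0))=R'$, and put $u=R'-\ell(z)$. Then $\Re u\geq0$, $u(s_0)=0$ and $u(0)\neq0$. Since $R-|z|\leq|u|$, formulas \eqref{eq:X} and \eqref{eq:Witten} give $|\Db u|\leq C\lambda|u|$ on $A$, and $u$ is holomorphic on $\Omega\setminus A$. By the similarity principle, $u$ winds around $0$ near $s_0$. This contradicts $\Re u\geq0$.
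\end{proof}

Put $W(\tau)=\Re\oint_\tau e^{-ij\theta}g(z)$. On $A$ we have $\Db(g\circ z)=-\lambda e^{ij\theta}|X(z)|_h^2$. Integration by parts in $\theta$ gives
\begin{equation}\label{eq:W}
W'(\tau)=jW(\tau)-\lambda\oint_\tau|X(z)|_h^2\qquad\text{for } 0<\tau<1 .
\end{equation}

\begin{lema}\label{lem:positive}
We have $W(1)\geq0$.
\end{lema}

\begin{proof}
If $\beta=0$, then $g(z)$ is holomorphic on $\{\tau>1\}\cup\{\infty\}$, so $W(1)=0$. Let $\beta>0$. Since $z$ is holomorphic for $1<\tau<2$, we have $W(1)=e^{-j}W(2)$. The function $g(\psi(e^2s)+S(\beta s))$ is holomorphic for $1\leq|s|\leq1/\beta$, and the argument of $g$ stays in $B_{2\rho}$. Moving the contour to $|s|=1/\beta$ and rescaling $s$, we get
\[
W(2)=\beta^j\,\Re\oint_0s^{-j}g\big(\psi(e^2s/\beta)+S(s)\big)\geq\beta^j\Big(\Re\,[s^j]\,g(S(s))-\sigma\sup_{B_{2\rho}}|dg|\Big)\geq0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}\ref{item:zero},\ref{item:seed}]
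\ref{item:zero} The first claim is Lemma \ref{lem:max}. By \eqref{eq:W}, the function $e^{-j\tau}W(\tau)$ is non-increasing on $[0,1]$. If $U_0=0$, then $W(0)=0$, so by Lemma \ref{lem:positive} this function is constant. Thus $X(z)=0$ on $A$, and $\psi=0$. For $\alpha=0$ this means that $z=0$.

\ref{item:seed} Put $I=\oint_1|z|$. All Fourier coefficients of $z$ on the circle $\{\tau=1\}$ have norm at most $I$. Those of index $k\leq0$ are the coefficients of $\psi$, so $\sup_{\tau\geq2}|\psi|\leq I\sum_{k\geq0}e^{-k}\leq2I$. If $I\geq\sigma/4$ we are done. Otherwise $\beta=1$, so the coefficient of index $k>0$ is $e^{-k}[s^k]S$. Hence $\sigma\leq\rho\leq je^jI$.
\end{proof}

\subsection{The energy estimate}

\begin{lema}\label{lem:energy}
The number $M=\lambda\int_A|X(z)|_h^2$ is at most $C$, and
\[
\int_A|\nabla v|\leq\oint_0\Re U+C\eta .
\]
\end{lema}

\begin{proof}
Integrate \eqref{eq:W} over $[0,1]$. Since $W(1)\geq 0$ and $|g|\leq\Phi$, we get
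\begin{equation}\label{eq:M}
M=W(0)-W(1)+j\int_0^1W\,d\tau\leq\oint_0\Re U+j\int_Av\leq C .
\end{equation}
Put $|\nabla z|_h^2=|\partial_\tau z|_h^2+|\partial_\theta z|_h^2$. The form $(|\nabla z|_h^2-|\Db z|_h^2)\,d\tau\wedge d\theta$ is a constant multiple of the pullback by $z$ of the K\"ahler form of $h$. The latter is exact, so the integral of this pullback over $\PP^1$ is zero. Outside $A$, the derivative $\Db z$ vanishes for $\tau<2$ and equals $-2\beta b\,S'(\beta b)$ for $\tau>2$. Where the last expression is nonzero, $z$ lies in $B_{R_0}$. Therefore
\[
\int_A|\nabla z|_h^2\leq\int_{\PP^1}|\Db z|_h^2\leq\lambda M+C .
\]
The function $\Phi$ is locally Lipschitz, so $v\in W^{1,p}$. By the definition of $\Phi$ we have $|\nabla v|\leq|X(z)|_h|\nabla z|_h$ almost everywhere. The Cauchy--Schwarz inequality gives
\[
\int_A|\nabla v|\leq(M/\lambda)^{1/2}(\lambda M+C)^{1/2}\leq M+C/\lambda ,
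\]
and we conclude by \eqref{eq:M}.
\end{proof}

Put $v^*(\theta)=\max_{0\leq\tau\leq1}v(\tau,\theta)$, viewed as a function on the unit circle. By \eqref{eq:Phi}, on this circle we have $v^*\geq v\geq|U|$.

\begin{lema}\label{lem:excess}
Each of the nonnegative numbers
\[
\oint_0(v^*-\Re U),\qquad \int_A\big(|\nabla v|-|\partial_\tau v|\big),\qquad\oint_1v
\]
is at most $C\eta$.
\end{lema}

\begin{proof}
Put $v_*(\theta)=\min_{0\leq\tau\leq1}v(\tau,\theta)$. Its mean value is at most $\eta$. For almost every $\theta$, the integral $\int_0^1|\partial_\tau v|\,d\tau$ is at least $v^*-v_*$. Averaging over $\theta$ and comparing with Lemma \ref{lem:energy}, we see that the sum of the first two numbers is at most $C\eta$. The same integral is also at least $v(0,\theta)+v(1,\theta)-2v_*$. Since $v(0,\theta)\geq\Re U$, this bounds the third number.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}\ref{item:energy}]
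By \eqref{eq:Phi}, $z$ maps $A'$ into $B_{R_0}$, where $|X|_h=|dg|$. So the first inequality follows from $M\leq C$. The function
\[
U-P=i\Im U_0+\sum_{k>0}(U_k-\overline{U_{-k}})s^k
\]
has no negative Fourier coefficients, and its mean value is imaginary. Hence $\Re\oint_0(U-P)^2\leq0$. As $P$ is real, this means that $\oint_0|U-P|^2\leq2\oint_0(\Im U)^2$. Finally,
\[
(\Im U)^2\leq2|U|\,(|U|-\Re U)\leq C(v^*-\Re U),
\]
so the second inequality follows from Lemma \ref{lem:excess}.
\end{proof}

\subsection{The gap}\label{sec:gap}

The point of the next lemma is that the exponent is greater than $1$.

\begin{lema}\label{lem:area}
If $P\leq\delta$ on the unit circle, then $A\setminus A'$ has area at most $C\eta^{3/2}$.
\end{lema}

\begin{proof}
We bound the projections of $A\setminus A'$ to both coordinate axes. Put $\delta_1=\frac12(\delta+\delta')$ and $\Theta=\{\theta: v^*(\theta)\geq\delta_1\}$. On $\Theta$ we have
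\[
(v^*-\Re U)+|U-P|\geq v^*-P\geq\delta_1-\delta .
\]
By Lemma \ref{lem:excess}, Proposition \ref{prop:key}\ref{item:energy} and the Chebyshev inequality, $\Theta$ has measure at most $C\eta$. It contains the projection of $A\setminus A'$ to the $\theta$-axis.

If $\Theta$ is the whole circle, then $\eta\geq1/C$ and there is nothing to prove. Otherwise, every circle $\{\tau=c\}$ in $A$ contains a point where $v<\delta_1$. So on each such circle which meets $A\setminus A'$, the variation of $v$ is at least $\delta'-\delta_1$. On the other hand, $|\partial_\theta v|^2\leq2|\nabla v|\,(|\nabla v|-|\partial_\tau v|)$. We may assume $\eta\leq 1$, so Lemmas \ref{lem:energy} and \ref{lem:excess} give $\int_A|\partial_\theta v|\leq C\eta^{1/2}$. Therefore the projection of $A\setminus A'$ to the $\tau$-axis has measure at most $C\eta^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}\ref{item:gap}]
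By \eqref{eq:Phi}, we have $\eta\leq C(\omega(z)+1/\lambda)\leq2C\omega_0$. The functions $|z|$ and $v$ are bounded by $C$, so Lemma \ref{lem:area} gives
\[
\omega(z)\leq\int_{A'}|z|+C\omega_0^{1/2}\Big(\omega(z)+\frac1\lambda\Big),\qquad
\eta\leq\int_{A'}v+\frac1\lambda+C\omega_0^{1/2}\eta .
\]
It remains to choose $\omega_0$ so that $C\omega_0^{1/2}\leq\frac12$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Put $\nu=\nu(f)$ and fix $0<\delta<\delta'<\delta(f)$. For suitable $R_0$, $R$ and $a$ we are in Setting \ref{setting}, with $g=f$ and $j=\nu$. Choose $w\in B_{R_0/2}$ such that $\ini(f)(w)$ is real and positive. Then $S(s)=sw$, together with a small $\sigma>0$, is a seed.

For $z\in E$ put $a_1(z)=\oint_0e^{-i\theta}z$, and consider the bounded open set
\[
\cO=\{z\in E:\ \sup|z|<1,\quad \omega(z)<\omega_0,\quad \Re\ini(f)(a_1(z))<\delta\}.
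\]
It contains $0$ and is invariant under the rotations by $\nu$-th roots of unity. If $z$ is a fixed point of $K_{\lambda,\alpha}$, then $a_1(z)=z'(0)$ and the function $U$ is holomorphic on $\D$. Hence $U_0=\ini(f)(a_1(z))$, and $P$ is the constant $\Re U_0$.

\smallskip\noindent\textbf{Step 1.} Consider the fixed points of $K_{\lambda,\alpha}$ in $\overline\cO$. The origin is the only critical point in the compact set $\{\phi\leq\delta'\}$. So by the first inequality of Proposition \ref{prop:key}\ref{item:energy}, we have $\int_{A'}|z|\to0$ as $\lambda\to\infty$, uniformly in $\alpha$ and $z$. Since $P\leq\delta$, parts \ref{item:gap} and \ref{item:energy} give, again uniformly,
\begin{equation}\label{eq:limits}
\omega(z)\to0,\qquad\oint_0|U-P|^2\to0,\qquad\oint_1v\to0 .
\end{equation}
The function $\Phi$ has a positive lower bound outside each neighborhood of $0$, so $\oint_1|z|\to0$ as well. By part \ref{item:seed}, the map $K_{\lambda,1}$ has no fixed points in $\overline\cO$ for large $\lambda$.

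\smallskip\noindent\textbf{Step 2.} We claim that for every large $\lambda$, some $K_{\lambda,\alpha}$ has a fixed point on $\partial\cO$. Suppose not. Then $\deg(K_{\lambda,0},\cO)=\deg(K_{\lambda,1},\cO)=0$. Let $p$ be a prime factor of $\nu\geq 2$, and let $G$ be the group of rotations of order $p$. Every $z\in E^G$ has $a_1(z)=0$. So by Proposition \ref{prop:key}\ref{item:zero}, for each $\lambda'\in[0,\lambda]$ the only fixed point of $K_{\lambda',0}$ in $E^G$ is $0$. Therefore
\[
\deg(K_{\lambda,0}|_{E^G},\cO\cap E^G)=\deg(K_{0,0}|_{E^G},\cO\cap E^G)=1,
\]
contrary to Lemma \ref{lem:modp}.

\smallskip\noindent\textbf{Step 3.} Let $z_\lambda\in\partial\cO$ be a fixed point from Step 2. For large $\lambda$ we have $|z_\lambda|<R$ and $\omega(z_\lambda)<\omega_0$, so $P=\delta$. By \eqref{eq:limits}, the functions $s^{-\nu}f(z_\lambda(s))$ converge to $\delta$ locally uniformly on $\D$. By the Montel theorem, a sequence of the maps $z_\lambda|_\D$ converges to a holomorphic map $\gamma\colon\D\to\B$ with $\gamma(0)=0$ and $f(\gamma(s))=\delta s^\nu$.

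The Schwarz lemma gives $|\gamma(s)|\leq |s|$, so $\delta=\ini(f)(\gamma'(0))\leq\|\ini(f)\|$. As $\delta<\delta(f)$ was arbitrary, we get $\delta(f)\leq\|\ini(f)\|$. A second application of the Montel theorem gives a disc with $\delta=\delta(f)$. Finally, every path from $0$ to $z$ has $f$-length at least $\int_0^{|z|}\min_{|x|=r}|df(x)|\,dr$. This proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FP}]
Let $(f_t)$ be the family and $\mu$ its Milnor number. We may assume that $\mu\geq1$. By finite determinacy \cite[\S I.2.2]{GLS}, truncation in degree $\mu+1$ changes neither $\mu$ nor $\nu$, so we may assume that the $f_t$ are polynomials of bounded degree. Fix $t_0$, and rescale so that $0$ is the only critical point of $f_{t_0}$ in $\overline\B$. The total Milnor number in $\B$ is conserved, so the same holds for $t$ near $t_0$. By \eqref{eq:main}, the norms $\|\ini(f_t)\|$ have a positive lower bound for such $t$. The terms of $f_t$ of degree less than $\nu(f_{t_0})$ tend to zero as $t\to t_0$, so $\nu(f_t)\geq\nu(f_{t_0})$ near $t_0$. The opposite inequality holds by semicontinuity.
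\end{proof}

\begin{example}\label{ex:sharp}
For $c>0$ put $f_c=z_1^\nu+c\,(z_2^{\nu+1}+\dots+z_n^{\nu+1})$. Then $\|\ini(f_c)\|=1$. As $c\to\infty$, the numbers $\min_{|z|=r}|df_c|$ increase to $\nu r^{\nu-1}$. So the right-hand side of \eqref{eq:main}, and with it $\delta(f_c)$, tends to $1$. For $f=z_1^2+\dots+z_n^2$ we have equality in \eqref{eq:main}.
\end{example}

\section{Proof of Theorem \ref{theo:stable}}\label{sec:stable}

In this section $f$ is as in Theorem \ref{theo:stable}, and $\sup_\B|dg-df|$ is small. So $g$ has $\mu$ critical points counted with multiplicity, all close to $0$. We write $\eps=\eps(g)$. We first compare $\dist_g$ with the Euclidean distance.

\begin{lema}\label{lem:dist}
The following hold.
\begin{enumerate}
\item\label{item:Loj} Inequality \eqref{eq:Loj} holds with $L=\mu$ and with $c$ depending only on $f$.
\item\label{item:lower} If \eqref{eq:Loj} holds, then $\dist_g(x,y)\geq\frac c2(4\mu)^{-L}|x-y|^{L+1}$ for all $x,y\in\B$.
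\item\label{item:upper} For all $p,q\in\Crit g$ we have $\dist_g(p,q)\leq8\mu\eps$.
\end{enumerate}
\end{lema}

\begin{proof}
\ref{item:Loj} There is $c_0>0$, depending only on $f$, such that $dg\colon\{|dg|<c_0\}\to B_{c_0}$ is proper of degree $\mu$. It is enough to consider a point $z$ with $|dg(z)|<c_0/2$. Choose a linear form $\ell$ of norm $1$ with $|\ell(z-p)|\geq c_1|z-p|$ for all $p\in\Crit g$, where $c_1>0$ depends only on $n$ and $\mu$. The function
\[
w\longmapsto\prod_{dg(x)=w}\ell(z-x),
\]
with factors repeated according to multiplicity, is holomorphic on $B_{c_0}$. It is bounded by $2^\mu$ and vanishes at $w=dg(z)$. By the Cauchy estimates, its modulus at $w=0$ is at most $C|dg(z)|$.

\ref{item:lower} A path from $x$ to $y$ crosses every sphere with center $x$ and radius $r\leq|x-y|$. For a set of radii of measure at least $|x-y|/2$, this sphere is at distance at least $|x-y|/4\mu$ from $\Crit g$.

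\ref{item:upper} We may assume $\mu\geq2$. Suppose first that $g$ is a Morse function with distinct critical values, so it is a morsification of $f$. Choose a general point $u_0\in\C$ within distance $2\eps$ of all critical values. The segments joining them to $u_0$ form a distinguished system of paths. The thimble over the segment from $g(p)$ is swept out by the gradient lines of $\Re\big(\overline{(u_0-g(p))}\,g\big)$ issuing from $p$. These lines have $g$-length $|u_0-g(p)|\leq2\eps$. Since $\eps$ is small, they stay in a fixed Milnor ball of $f$. The boundaries of the thimbles form a distinguished basis of vanishing cycles, and the Dynkin diagram of such a basis is connected \cite{Ga,La}, see \cite[\S3]{AGV}. So any two thimbles are joined by a chain of intersecting ones, and $\dist_g(p,q)\leq4\mu\eps$.

In general, $g$ is a $C^1$-limit of such functions $\tilde g$, and $\eps(\tilde g)\to\eps$. Fix a small $r>0$. For $\tilde g$ close to $g$, we have $|dg|\leq2|d\tilde g|$ outside the balls of radius $r$ around the points of $\Crit g$, and each of these balls contains a critical point of $\tilde g$. Any path can be shortcut so that it crosses each ball at most once, along a segment. Hence $\dist_g(p,q)\leq8\mu\eps(\tilde g)+Cr$. Now let $\tilde g\to g$, and then $r\to0$.
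\end{proof}

Next, we show that a seed exists at every scale where the terms of low degree are not negligible.

\begin{lema}\label{lem:seed}
For every $j\geq1$ there is $C=C(n,j)$ with the following property. Let $Q=Q_1+\dots+Q_j$ be a polynomial on $\C^n$, with $Q_k$ homogeneous of degree $k$, and let $\rho>0$. Then there is a polynomial map $S\colon \C\to\C^n$ of degree at most $j$ such that $S(0)=0$, $\max_{|s|\leq1}|S|=\rho$, and
\[
\Re\,[s^j]\,Q(S(s))\geq\frac1C\sum_{k=1}^j\|Q_k\|\rho^k .
\]
\end{lema}

\begin{proof}
After rescaling we may assume $\rho=1$. Rotating $s$, we may replace the real part by the modulus. The maximum of $|[s^j]Q(S)|$ over all admissible $S$ is a seminorm on a finite-dimensional space, so it suffices to check that it is a norm. Let $Q\neq0$ have order $k$, and let $Q_k(w)\neq0$. If $k=j$, then $[s^j]Q(sw)\neq0$. If $k<j$, then $[s^j]Q\big((s+xs^{j-k+1})w\big)$ is a polynomial in $x$ with linear term $kQ_k(w)x$. In both cases $[s^j]Q(S)$ is a nonzero holomorphic function of $S$. By the maximum principle, it does not vanish on the whole unit sphere.
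\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:stable}]
By Lemma \ref{lem:dist}\ref{item:Loj}, it is enough to prove the statement involving $L$. The bound for $|p-q|$ follows from Lemma \ref{lem:dist}\ref{item:lower},\ref{item:upper}. To bound $D^kg(p)$, replace $g$ by $g(p+\cdot)-g(p)$. The new function is still $C^1$-close to $f$ on $B_{3/4}$. Put $g^x=(1-x)f+xg$ for $x\in[0,1]$.

Take $j=\nu-1$, $R_0=\frac14$ and $R=\frac12$. There are numbers $a$ and $\delta'$, depending only on $f$, such that all $g^x$ fit into Setting \ref{setting}. Put $\delta=\delta'/2$. The number $\omega_0$ of Proposition \ref{prop:key} then depends only on $f$. Put
\[
\cO=\{z\in E:\ \sup|z|<1,\quad\omega(z)<\omega_0\}.
\]

\smallskip\noindent\textbf{Step 1.} We show that if $g$ has a seed $(S,\sigma)$, then $\sigma\leq C\eps^{1/(L+1)}$.

Let $z$ be a fixed point either of the map $K_{\lambda,0}$ for some $g^x$, or of the map $K_{\lambda,\alpha}$ for $g$. The function $f(z(s))$ vanishes at $0$ to order greater than $j$. Hence $|U_k|\leq\sup_{B_R}|g-f|$ for $k\leq0$, and we have $P\leq\delta$ if $g$ is close enough to $f$. We may also assume that $|dg^x|\geq c_2>0$ on $B_R\setminus B_{\omega_0/8}$. Then Proposition \ref{prop:key}\ref{item:energy} gives
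\[
\int_{A'}|z|\leq\frac{\omega_0}{8}+\frac{C}{c_2^2\lambda}.
\]
By parts \ref{item:zero} and \ref{item:gap}, for large $\lambda$ no such $z$ lies on $\partial\cO$.

For $g^0=f$ every fixed point has $U_0=0$. So by part \ref{item:zero}, the map $K_{\lambda,0}$ has only the fixed point $0$ for all $\lambda\geq0$, and its degree on $\cO$ is $1$. Now fix a large $\lambda$, and deform first $x$ and then $\alpha$ from $0$ to $1$. By homotopy invariance, the map $K_{\lambda,1}$ for $g$ has a fixed point $z=z_\lambda\in\cO$.

Let $\lambda\to\infty$ with $g$ fixed. By Lemma \ref{lem:dist}\ref{item:upper}, for every $\eps'>8\mu\eps$ the compact set $\{\eps'\leq\phi\leq\delta'\}$ contains no critical point. So the first inequality of part \ref{item:energy} gives $\limsup\int_{A'}v\leq8\mu\eps$. By parts \ref{item:gap} and \ref{item:energy}, we get $\limsup\oint_1v\leq C\eps$. Lemma \ref{lem:dist}\ref{item:lower} and \eqref{eq:Phi} show that $|z|^{L+1}\leq Cv$. Hence by part \ref{item:seed} and the H\"older inequality,
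\[
\sigma\leq C\limsup_{\lambda\to\infty}\oint_1|z_\lambda|\leq C\eps^{1/(L+1)} .
\]

\smallskip\noindent\textbf{Step 2.} Let $g_k$ be the homogeneous part of $g$ of degree $k$, and put $N(\rho)=\sum_{k<\nu}\|g_k\|\rho^k$. Suppose that $0<\rho<\frac18$ and $N(\rho)\geq\rho^\nu$. By the Taylor formula,
\[
\sup_{B_{2\rho}}|dg|\leq C\big(N(\rho)/\rho+\rho^{\nu-1}\big)\leq 2C\,N(\rho)/\rho .
\]
So Lemma \ref{lem:seed}, applied to $\sum_{k<\nu}g_k$, gives a seed with $\sigma\geq \rho/C$. By Step 1 we have $\rho\leq\rho_1:=C_1\eps^{1/(L+1)}$, where $C_1$ depends only on $f$, $c$ and $L$.

Thus $\|g_k\|\leq\rho^{\nu-k}$ for all $k<\nu$ and all $\rho\in(\rho_1,\frac18)$. If $\rho_1<\frac18$, we let $\rho\to\rho_1$ and obtain \eqref{eq:stable}. If $\rho_1\geq\frac18$, then \eqref{eq:stable} follows from the Cauchy estimates.
\end{proof}

\begin{example}\label{ex:Fermat}
Let $\nu\geq3$, $f=\sum_iz_i^\nu$ and $g=f-\nu t^{\nu-1}\sum_iz_i$. Then \eqref{eq:Loj} holds with $L=\nu-1$, uniformly in $t$, and $\eps(g)$ is a positive constant times $|t|^\nu$. At the critical point $p=(t,\dots,t)$, the norm $|D^kg(p)|$ is a positive constant times $|t|^{\nu-k}$ for $2\leq k<\nu$. The diameter of $\Crit g$ is a positive constant times $|t|$. So all exponents in the statement involving $L$ are attained, for every $n$ and every $\nu\geq 3$. For $n=1$ we have $L=\mu$, so those in \eqref{eq:stable} are attained as well.
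\end{example}

\section{Proof of Theorem \ref{theo:jump}}\label{sec:jump}

Write $F(z,t)=f_t(z)$. Let $\mathcal N\subseteq\C^{n+1}\times\check\PP^n$ be the closure of the graph of the Gauss map $(z,t)\mapsto[dF(z,t)]$, defined where $dF\neq0$. It has pure dimension $n+1$. Let $\mathcal N_0\subseteq\check\PP^n$ be its fiber over the origin. Let $m$ be the multiplicity of $f_t$ for small $t\neq0$, so that $m=\min_k\nu(F_k)$. Since $f_0$ has an isolated singularity, the critical locus of $F$ has dimension at most $1$ and meets $\{t=0\}$ only at the origin.

\begin{lema}\label{lem:Nash}
If $2\leq m<\nu(f_0)$, then $\mathcal N_0=\check\PP^n$.
\end{lema}

\begin{proof}
Suppose not. Then $[dt+\ell]\notin\mathcal N_0$ for a general linear form $\ell$ in $z$. Put $G_t(z)=F(z,t-\ell(z))$. Near the origin, every critical point of $G_t$ corresponds to a critical point of $F$, and $F$ vanishes at such points. As $\ell$ is general, $G_0$ has an isolated singularity. Moreover $\eps(G_t)=0$ on a small ball. For small $t\neq 0$, the origin is a critical point of $G_t$ of multiplicity $m$. By Theorem \ref{theo:stable} we get $\nu(G_0)\leq m$. But $\nu(F_0)>m$, and $\nu(F_k)\geq m$ for $k\geq1$. So $F$ has order greater than $m$ as a function of $(z,t)$, a contradiction.
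\end{proof}

\begin{lema}\label{lem:ineq}
If $2\leq m<\nu(f_0)$, then $d\geq1$, and near the origin we have
\begin{equation}\label{eq:Nash}
|z|^d\,|\partial_tF|\leq C\big(|z|\,|\partial_zF|+|t|\,|\partial_tF|\big).
\end{equation}
\end{lema}

\begin{proof}
Near $[dt]$ we use the affine coordinates $\xi$ of the point $[\xi\cdot dz+dt]$. By Lemma \ref{lem:Nash}, the point $o=(0,[dt])$ lies in $\mathcal N$. Since $f_0$ has an isolated singularity, the germ $(\xi,t)\colon(\mathcal N,o)\to(\C^{n+1},0)$ is finite. Let $d'\geq1$ be its degree.

We claim that $d'\leq d$. For small $t\neq 0$, consider a point $(z,t,[dt])$ of $\mathcal N$ near $o$. Along each punctured branch of the critical locus of $F$, the Milnor number of $f_t$ is constant. By the theorem of L\^e and Saito \cite{LS}, at the points of such a branch $[dt]$ is not a limit of the directions $[dF]$. Hence $dF(z,t)\neq0$. So $z$ is a critical point of $f_t$ other than $0$, and the local degree of $(\xi,t)=(\partial_zF/\partial_tF,t)$ there is the Milnor number of $f_t$ at $z$. These numbers add up to at most $d$, as claimed.

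Each coordinate $z_i$ is a root of its characteristic polynomial with respect to this finite map:
\[
z_i^{d'}+c_1(\xi,t)z_i^{d'-1}+\dots+c_{d'}(\xi,t)=0 .
\]
All $c_k$ are holomorphic and vanish at $(0,0)$. By Lemma \ref{lem:Nash}, the fiber over each point $(\xi,0)$ contains a point with $z=0$, so $c_{d'}(\xi,0)=0$. Therefore $|z|^d\leq|z|^{d'}\leq C(|z||\xi|+|t|)$ near $o$. This is \eqref{eq:Nash} at the points where $|\partial_zF|/|\partial_tF|$ is small. At the other points, \eqref{eq:Nash} holds because $d\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:jump}]
Put $\nu=\nu(f_0)$. If $m=\nu$, there is nothing to prove. If $m=1$, then $d=\mu(f_0)\geq\nu-1$, so $\nu(F_k)\geq1\geq\nu-kd$ for $k\geq1$. Hence we may assume that $2\leq m<\nu$.

Fix a real number $\beta>d$. Let $w$ be the weighted order in which each $z_i$ has weight $1$ and $t$ has weight $\beta$. For general $(\zeta,\zeta_0)\in\C^{n+1}$, consider the arc $(z,t)=(r\zeta,r^\beta\zeta_0)$ with $r\to0^+$. Along it, $|\partial_tF|$ is comparable to $r^{w(F-F_0)-\beta}$, while $|z||\partial_zF|=O(r^{w(F)})$ and $|t|=o(|z|^d)$. So \eqref{eq:Nash} gives
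\[
w(F-F_0)\geq w(F)+\beta-d>w(F).
\]
It follows that $w(F)=w(F_0)=\nu$, that is, $\nu(F_k)+k\beta\geq\nu$ for all $k$. Letting $\beta\to d$ proves the theorem.
\end{proof}

Equality holds in \eqref{eq:jump} for $f_t=z^m(z^d+t)$, with any $m\geq 2$ and $d\geq 1$. If $f_t$ is a polynomial of degree $k$ in $t$, Theorem \ref{theo:jump} gives only $\nu(f_0)-\nu(f_t)\leq kd$. Our method does not remove the factor $k$.

\begin{question}\label{q:jump}
Does \eqref{eq:jump} hold for every deformation of an isolated hypersurface singularity?
\end{question}

If it does, it is sharp for nonlinear deformations of plane curves as well. Indeed, for $2\leq m<M\leq2m$ consider the family $y^M-(x^2-ty)^m$, which is of the type used in \cite{Fe}. Its multiplicity drops from $M$ to $m$. Its Milnor number drops from $(M-1)(2m-1)$ to $(m-1)(2M-1)$, that is, by $M-m$.

\end{document}
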